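\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsfonts,amsmath,hyperref,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hess}{\mathrm{Hess}\,}

\begin{document}

\title{Fiberwise convexity in the restricted three body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Finsler geometry, fiberwise convexity, Moser regularization, 3-body problem}

\begin{abstract}
We determine for which masses the Moser regularized circular restricted three body problem, planar or spatial, is fiberwise convex below its first critical value.
Around a primary carrying at most half of the total mass this holds at all such energies, so the motion is the geodesic flow of a Finsler metric on a sphere.
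Around a primary of mass $1/2<m<1$ it fails precisely on an interval of energies adjacent to the critical value, and the length of this interval is of order $(2m-1)^4(1-m)^{2/3}$.
The method also gives fiberwise convexity for the spatial Hill lunar problem and around the lighter center of the Euler problem.
\end{abstract}

\maketitle

\section{Introduction}

In the circular restricted three body problem a massless satellite moves in $\R^n$, $n=2$ or $3$, attracted by two primaries of total mass one. We single out one primary and denote its mass by $m$. We write the energy as $-c$ and the first critical value as $-c_1$. For $c>c_1$ the chosen primary is surrounded by its own component of the energy hypersurface. Moser's regularization \cite{M}, in which the momentum serves as base point and the position as covector, turns this component into a closed hypersurface
$$
\Sigma_c\subset T^*S^n.
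$$
Its fibers are starshaped, by \cite{AFKP} in the planar and by \cite{CJK} in the spatial case. We call $\Sigma_c$ \emph{fiberwise convex} if every fiber has positive definite second fundamental form.

Cieliebak, Frauenfelder and van Koert \cite{CFK} asked whether $\Sigma_c$ is fiberwise convex, and proved that it is for the planar rotating Kepler problem, where $m=1$. Lee \cite{L1} proved the same for the planar Hill lunar problem, which is a rescaled limit for $m\to0$. For two primaries of positive mass the question is recorded as open in \cite{F,L2,K}, and we know of no later answer. It turns out that the answer depends on the primary.
\\ \\
\textbf{Theorem~A:} \emph{Let $0<m\leq1/2$. In the planar and in the spatial restricted three body problem, $\Sigma_c$ is fiberwise convex for every $c>c_1$.}
\\ \\
Hence $\Sigma_c$ is the unit cotangent bundle of a Finsler metric on $S^n$, see \cite[Section 14.8]{BCS}, and all orbits around the lighter primary, collision orbits included, are reparametrized geodesics. As explained in \cite{CFK}, the Conley--Zehnder indices of periodic orbits are then Morse indices, so none of them is negative. In view of the rotating Kepler problem one might expect the heavier primary to behave at least as well. In fact an arbitrarily small second mass destroys fiberwise convexity near the critical value.
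\\ \\
\textbf{Theorem~B:} \emph{Let $1/2<m<1$ and $n\in\{2,3\}$. There is a number $c_*=c_*(m,n)>c_1$ such that $\Sigma_c$ is fiberwise convex if and only if $c>c_*$. For $c_1<c<c_*$ some fiber bounds a nonconvex domain. Moreover, with a constant $C$ independent of $m$,
$$
C^{-1}(2m-1)^4(1-m)^{2/3}\leq c_*-c_1\leq C(2m-1)^4(1-m)^{2/3}.
$$}

An explicit upper bound for $c_*$ is given in Proposition~\ref{prop:threshold}. The closest precedent for this dichotomy is Kim's work \cite{K} on the planar Euler problem of two fixed centers, in which the frame does not rotate. Kim proved fiberwise convexity for equal masses, disproved it around the heavier center near the critical energy, and conjectured it around the lighter center on the basis of numerical experiments \cite[Remark~1.5]{K}. Our last result confirms this conjecture, and it extends the theorems of \cite{CFK} and \cite{L1} to three dimensions.
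\\ \\
\textbf{Theorem~C:} \emph{Below the critical value, the following regularized components are fiberwise convex, in the plane as well as in space: the bounded component of the rotating Kepler problem, the bounded component of Hill's lunar problem, and the component of the Euler problem around a center of mass $m\leq1/2$.}
\\ \\
Here is the idea behind the proofs. For fixed momentum, each of these Hamiltonians is an affine function of the position minus a potential $V$. The fiber over infinity is a round sphere. If we move the base point until a fiber first ceases to be strictly convex, then along some tangent line of that fiber both the second and the third derivative of $V$ vanish. This condition involves neither the momentum nor the energy. For the rotating Kepler problem it would give a common zero of the second and third Legendre polynomials. For two primaries we exclude it by estimating one angle in the triangle formed by the three bodies. No step relies on a computer.

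Fiberwise convexity should not be confused with convexity of a double cover of the planar problem in $\R^4$, or with dynamical convexity. Convex embeddings were found in \cite{AFFHK} around a light primary away from the critical value, and by Liu and Salom\~ao up to the critical value for equal masses \cite{LS1} and for Hill's problem \cite{LS2}. The latter authors also proved that both planar components are dynamically convex below the first critical value if the mass ratio is small \cite{LS3}. Combined with Theorem~B, this yields energy levels which are dynamically convex but not fiberwise convex.

\section{A family of starshaped hypersurfaces}\label{sec:family}

Fix $m,d>0$, a point $q_0\in\R^n$ and a skew-symmetric matrix $J$. Let $V(q)=m/|q|+V_0(q)$, where $V_0$ is smooth near the ball $\{|q|\leq d\}$. We consider the Hamiltonian
\begin{equation}\label{eq:H}
H(q,p)=\frac12|p|^2+\la p,J(q-q_0)\ra-V(q)=\frac12|p+J(q-q_0)|^2-\Omega(q),
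\end{equation}
where
$$
\Omega(q)=V(q)+\frac12|J(q-q_0)|^2.
$$
A subscript $w\in\R^n$ denotes the derivative with respect to $q$ along the constant vector $w$. Throughout this section we assume, for some number $c_1$, that
\begin{itemize}
\item[(H1)] $\Omega(q)\leq c_1$ for $|q|=d$;
\item[(H2)] $V_{uu}(q)>0$ for $0<|q|<d$ and $u=q/|q|$.
\end{itemize}
We set
$$
K_c=\{0<|q|<d:\ \Omega(q)\geq c\},\qquad
\Sigma_{c,p}=\{0<|q|<d:\ H(q,p)=-c\}\subset K_c.
$$
We regard $p$ as a point of $S^n=\R^n\cup\{\infty\}$ and $q$ as a covector at $p$. (The symplectic identification uses $-q$, which makes no difference for convexity.) Let $\Sigma_c\subset T^*S^n$ be the closure of the union of the fibers $\Sigma_{c,p}$. A fiber is called \emph{strictly convex} if its second fundamental form is positive definite. It then bounds a convex body.

\begin{lemma}\label{lem:star}
For $c>c_1$ each fiber of $\Sigma_c$ is a smooth radial graph over the unit sphere, depending smoothly on $c$ and on $p\in S^n$. The fiber over $\infty$ is a round sphere. For $p\in\R^n$, the fiber $\Sigma_{c,p}$ is strictly convex if and only if $V_{ww}<0$ for all of its nonzero tangent vectors $w$.
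\end{lemma}

\begin{proof}
Let $|u|=1$. The function $s\mapsto H(su,p)+c$ is strictly concave on $(0,d]$ by (H2). It tends to $-\infty$ as $s\to0$, and it is positive at $s=d$ by (H1). So it has exactly one zero, where its derivative is positive. This gives the radial graph for finite $p$, with $H<-c$ on its inside. The last assertion follows because the Hessian of $H$ in $q$ is $-\Hess V$.

Near $p=\infty$ we use the cotangent coordinates $(P,Q)$ given by
$$
p=\frac{P}{|P|^2},\qquad q=|P|^2Q-2\la P,Q\ra P.
$$
Since $|q|=|P|^2|Q|$ and $\la p,Jq\ra=\la P,JQ\ra$, the equation $|q|(H+c)=0$ becomes
$$
|Q|\Big(\frac12-\la P,Jq_0\ra+|P|^2\big(\la P,JQ\ra+c-V_0(q)\big)\Big)=m.
$$
For $P=0$ this is the sphere $|Q|=2m$. For small $P$ the implicit function theorem provides a smooth family of nearby radial graphs of solutions. If $P\neq0$ is small, such a graph lies in $\{0<|q|<d\}$ and hence equals $\Sigma_{c,p}$.
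\end{proof}

By (H1) and the lemma, the part of $\Sigma_c$ over $\R^n$ is a connected component of $H^{-1}(-c)$. Thus $\Sigma_c$ is the regularized component around the origin.

We call $q$ a \emph{flat point} of $V$, with \emph{flat direction} $w$, if $|w|=1$ and
$$
V_{ww}(q)=V_{www}(q)=0.
$$
The next lemma is a form of the classical fact that a convex curve has no ordinary inflection point.

\begin{lemma}\label{lem:flat}
Let $c>c_1$. If $\Sigma_{c,p}$ bounds a convex body but is not strictly convex, then it contains a flat point with a flat direction tangent to $\Sigma_{c,p}$.
\end{lemma}

\begin{proof}
The second fundamental form is semidefinite but not definite. So there is a unit tangent vector $w$ at some $q\in\Sigma_{c,p}$ with $V_{ww}(q)=0$. Then
$$
H(q+sw,p)+c=-\frac16V_{www}(q)s^3+O(s^4).
$$
A tangent line does not enter the interior of a convex body. Hence the left hand side is nonnegative for small $s$ of both signs, and $V_{www}(q)=0$.
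\end{proof}

\begin{proposition}\label{prop:criterion}
If $c>c_1$ and $K_c$ contains no flat point, then $\Sigma_c$ is fiberwise convex.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:star}, the set of $p\in S^n$ with strictly convex fiber is open and contains $\infty$. The fiber over a limit point of this set bounds a convex body, so by Lemma~\ref{lem:flat} the set is closed. It is therefore all of $S^n$.
\end{proof}

\section{Flat points of the two-center potential}\label{sec:flat}

Let $0<m<1$ and $\mu=1-m$, let $e$ be the first standard basis vector, and put
\begin{equation}\label{eq:V}
V(q)=\frac mr+\frac\mu\rho,\qquad r=|q|,\quad\rho=|e-q|.
\end{equation}
Denote by $\gamma\in[0,\pi]$ the angle between $q$ and $e-q$, so that
\begin{equation}\label{eq:cosine}
1=r^2+\rho^2+2r\rho\cos\gamma.
\end{equation}
We shall constantly use the quantities
$$
t=\frac r\rho,\qquad k=\frac\mu m\,t^3,\qquad\kappa=k^{1/3}.
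$$
For a unit vector $w$ let $x=\la w,q\ra/r$ and $y=\la w,e-q\ra/\rho$. The expansion of the Newtonian potential in Legendre polynomials gives
\begin{align}
V_{ww}&=\frac m{r^3}\Big((3x^2-1)+k(3y^2-1)\Big),\label{eq:V2}\\
V_{www}&=-\frac{3m}{r^4}\Big((5x^3-3x)-kt(5y^3-3y)\Big).\label{eq:V3}
\end{align}
Note that $27(5x^3-3x)^2=\varphi(3x^2-1)$ for the cubic
$$
\varphi(\sigma)=(1+\sigma)(4-5\sigma)^2=16-24\sigma-15\sigma^2+25\sigma^3.
$$
From $\varphi'(\sigma)=3(5\sigma+2)(5\sigma-4)$ we see that $0\leq\varphi\leq\varphi(2)=108$ on $[-1,2]$.

\begin{lemma}\label{lem:sigma}
Let $q$ be a flat point with flat direction $w$, and set $\sigma=3x^2-1$. Then $-\sigma/k\in[-1,2]$ and
\begin{equation}\label{eq:phi}
\varphi(\sigma)=(kt)^2\varphi(-\sigma/k),
\end{equation}
\begin{equation}\label{eq:sigma}
-\frac32\sqrt k\,\sin\gamma\leq\sigma\leq\sqrt{2k}\,\sin\gamma.
\end{equation}
Moreover, $k>1/3$ or $kt>1/4$.
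\end{lemma}

\begin{proof}
By \eqref{eq:V2} we have $3y^2-1=-\sigma/k$, and then \eqref{eq:V3} gives \eqref{eq:phi}.

Write $|x|=\cos\alpha$ and $|y|=\cos\beta$ with $\alpha,\beta\in[0,\pi/2]$. The triangle inequality for angles between lines gives $|\alpha-\beta|\leq\min(\gamma,\pi-\gamma)$. Since
$$
\frac{1+k}{3k}\,\sigma=x^2-y^2=\sin(\alpha+\beta)\sin(\beta-\alpha)
$$
and $1+k\geq2\sqrt k$, we obtain
$$
|\sigma|\leq\frac32\sqrt k\,\sin\gamma\,\sin(\alpha+\beta).
$$
This proves the left inequality in \eqref{eq:sigma}. If $\sigma\geq0$ and $k\leq1$, then
$$
\cos(\alpha+\beta)\cos(\alpha-\beta)=x^2+y^2-1=\frac13\Big(-1+\sigma-\frac\sigma k\Big)\leq-\frac13.
$$
Hence $\sin(\alpha+\beta)\leq\sqrt8/3$, which proves the right inequality for $k\leq1$. If $\sigma\geq0$ and $k>1$, then $\alpha\leq\theta\leq\beta$, where $\cos\theta=1/\sqrt3$. On $[\theta,\beta]$ the derivative of $3\cos^2$ has absolute value at most $2\sqrt2$. To obtain the stated bound in this case we use the identity
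$$
3\sin(\beta-\alpha)=\sqrt{(1+\sigma)(2+\sigma')}-\sqrt{(1-\sigma')(2-\sigma)}
=\frac{3(\sigma+\sigma')}{\sqrt{(1+\sigma)(2+\sigma')}+\sqrt{(1-\sigma')(2-\sigma)}},
$$
where $\sigma'=\sigma/k$. The square of the last denominator equals $9\sin^2(\alpha+\beta)$, and it is also equal to
$$
8+2(\sigma-\sigma')+4\sigma\sigma'-S,\qquad S=9\sin^2(\beta-\alpha).
$$
Thus $S\big(8+2(\sigma-\sigma')+4\sigma\sigma'-S\big)=9(\sigma+\sigma')^2$. Completing the square in $\sigma-\sigma'$ turns this into
$$
\Big(3(\sigma-\sigma')-\frac S3\Big)^2=(9-S)\Big(\frac89S-4\sigma\sigma'\Big).
$$
If $S<9$ we conclude $\sigma\sigma'\leq\frac29S$, and for $S=9$ this holds since $\sigma\leq2$ and $\sigma'\leq1$. So $\sigma^2/k\leq2\sin^2\gamma$ in this case too.

Finally, suppose that $k\leq1/3$ and $kt\leq1/4$. Then $\sigma\in[-2k,k]\subset[-2/3,1/3]$, so
$$
\varphi(\sigma)\geq\min\big(\varphi(-2/3),\varphi(1/3)\big)=\frac{196}{27}>\frac{108}{16}.
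$$
This contradicts \eqref{eq:phi}.
\end{proof}

\begin{proposition}\label{prop:noflat}
Let $m\leq1/2$. At a flat point with $k<1$ we have
$$
k>\frac13\qquad\text{and}\qquad k\sin^2\gamma>3(1-\kappa)^2.
$$
\end{proposition}

\begin{proof}
Since $\mu\geq m$ we have $t\leq\kappa$, and thus $kt\leq\kappa^4$. As $3^{-4/3}<1/4$, Lemma~\ref{lem:sigma} shows that $k>1/3$. Hence $\kappa>0.693$, and $\eps:=1-\kappa$ lies in $(0,0.307)$.

Assume that $k\sin^2\gamma\leq3\eps^2$, and write $\sigma=\eps z$. By \eqref{eq:sigma},
$$
-2.6<-\frac{3\sqrt3}2\leq z\leq\sqrt6<2.45.
$$
By \eqref{eq:phi} and $kt\leq\kappa^4$, the number
$$
\Phi:=\frac{\varphi(\sigma)-\kappa^8\varphi(-\sigma/\kappa^3)}{1-\kappa^2}
$$
is nonpositive. Its numerator equals
$$
16(1-\kappa^8)-24(1+\kappa^5)\sigma-15(1-\kappa^2)\sigma^2+25(1+\kappa^{-1})\sigma^3.
$$
Therefore
$$
\Phi=16T-24Rz+\eps^2z^2\Big(\frac{25z}\kappa-15\Big),
$$
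where
$$
T=1+\kappa^2+\kappa^4+\kappa^6,\qquad R=\frac{1+\kappa^5}{1+\kappa}=1-2\eps+4\eps^2-3\eps^3+\eps^4.
$$
Here $T>1.8$ because $\kappa^2>0.48$, and $1\geq R\geq1-2\eps+3\eps^2\geq2/3$ because $\eps<1/3$. We reach a contradiction by showing that $\Phi>0$.

If $z\leq0$, then $\eps|z|<0.8$ and $16/\kappa<23.2$, so
$$
\Phi\geq28.8+16|z|-0.64\Big(\frac{25|z|}\kappa+15\Big)\geq19.2-7.2|z|>0.
$$
If $z\geq0$, we use $T=4\kappa R-2\eps^2+4\eps^3-2\eps^5+\eps^6\geq4\kappa R-2\eps^2$ to get
$$
\Phi\geq R(64\kappa-24z)+\eps^2(25z^3-15z^2-32).
$$
For $0\leq z\leq1.55$ the first bracket exceeds $7$ and the second exceeds $-33$. Hence $\Phi>14/3-33/10>0$. For $1.55\leq z\leq2.45$, the identity
$$
25z^3-15z^2-32=(z-2)^2(25z+85)+240z-372
$$
gives
$$
\Phi\geq R(64\kappa-24z)+\eps^2(240z-372).
$$
The right hand side is affine in $z$. It is positive at $z=1.55$, where its second term vanishes. At $z=2.45$ it equals $R(5.2-64\eps)+216\eps^2$. This is positive if $64\eps\leq5.2$. Otherwise it is at least $5.2-64\eps+216\eps^2$, which is positive since $64^2<4\cdot5.2\cdot216$.
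\end{proof}

\section{The restricted three body problem}\label{sec:r3bp}

We place the primary of mass $m$ at the origin and the other one at $e$. The Hamiltonian is then \eqref{eq:H} with the potential \eqref{eq:V}, the center of mass $q_0=\mu e$, and
$$
J(q_1,q_2,q_3)=(-q_2,q_1,0).
$$
In the planar case all third components are to be read as zero. The function $g(s)=1/s+s^2/2$ is strictly convex, with minimum $g(1)=3/2$. Since $|q-\mu e|^2=mr^2+\mu\rho^2-m\mu$, we have
\begin{equation}\label{eq:hat}
\widehat\Omega(q):=\Omega(q)+\frac12q_3^2=V(q)+\frac12|q-\mu e|^2=mg(r)+\mu g(\rho)-\frac{m\mu}2.
\end{equation}
For $0<r<1$ put
$$
W(r)=\Omega(re)=\frac mr+\frac\mu{1-r}+\frac12(r-\mu)^2.
$$
We have $1-r\leq\rho\leq1+r$ and $g(1+r)<g(1-r)$. So convexity of $g$ yields
\begin{equation}\label{eq:axis}
\Omega(q)\leq W(r)\quad\text{for }0<r<1,\quad\text{with equality only for }q=re.
\end{equation}
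The function $W$ is strictly convex and attains its minimum at a point $d\in(0,1)$. The point $L=de$ is the first Lagrange point, and the first critical value is $-c_1$ with $c_1=W(d)$, see \cite{AFKP}. In particular, (H1) holds.

\subsection{The first Lagrange point}
Let $\delta=1-d$ and $N(s)=1+s+s^2$. Using $W'(d)=0$ we define
$$
\lambda=m(d^{-2}-d)=\mu(\delta^{-2}-\delta),\qquad A=\frac m{d^3}+\frac\mu{\delta^3}.
$$
Then
\begin{equation}\label{eq:L1}
A-1=\frac\lambda d+\frac\lambda\delta=\frac\lambda{d\delta},\qquad
\frac m{d^3}=\frac{A-1}{N(d)},\qquad\frac\mu{\delta^3}=\frac{A-1}{N(\delta)}.
\end{equation}
Since $s^3/N(s)$ is increasing, $m\leq1/2$ is equivalent to $d\leq\delta$. From $m+\mu=1$ we get $(A-1)^{-1}=d^3/N(d)+\delta^3/N(\delta)$. As $3s^2\leq N(s)\leq3$ on $[0,1]$, it follows that
\begin{equation}\label{eq:A}
4\leq A\leq13,\qquad\delta^3\leq\mu\leq12\delta^3.
\end{equation}
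The values of $t$ and $k$ at $L$ are
$$
t_1=\frac d\delta,\qquad k_1=\frac{N(d)}{N(\delta)}<3,
$$
and $k_1\leq1$ exactly if $m\leq1/2$. For $0<r<d$ we have $t\leq r/(1-r)<t_1$, and hence $k<k_1$.

\subsection{Starshapedness}
The following lemma makes Section~\ref{sec:family} applicable for all masses. Together with Lemma~\ref{lem:star} it recovers the starshapedness below the first critical value proved in \cite{AFKP,CJK}.

\begin{lemma}
Hypothesis \emph{(H2)} holds for every $m\in(0,1)$.
\end{lemma}

\begin{proof}
By \eqref{eq:V2} we have $V_{uu}=mr^{-3}\big(2+k(3\cos^2\gamma-1)\big)$. This is positive if $k<2$ or $\cos\gamma\geq3/5$. So we may assume $d>\delta$ and $\cos\gamma<3/5$. If $\rho\leq6\delta/5$, then \eqref{eq:cosine} gives the contradiction
$$
1<d^2+\frac{36}{25}\delta^2+\frac{36}{25}d\delta=1+\frac\delta{25}(11\delta-14d)<1.
$$
Thus $\rho>6\delta/5$, and $k<(5/6)^3k_1<2$.
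\end{proof}

\section{The light primary}

It remains to see that the inequalities of Proposition~\ref{prop:noflat} cannot both hold in Hill's region.

\begin{lemma}\label{lem:angle}
Let $m\leq1/2$. If $q\in K_{c_1}$ and $k>1/3$, then $k\sin^2\gamma\leq3(1-\kappa)^2$.
\end{lemma}

\begin{proof}
We first show that $\cos\gamma>0$. Otherwise \eqref{eq:cosine} gives $\rho^2\geq1-r^2>\delta(1+d)$, so
$$
k<\frac{N(d)}{N(\delta)}\Big(\frac\delta{1+d}\Big)^{3/2}\leq\frac13.
$$
In the last step we used $N(\delta)\geq3\delta$ and $\delta N(d)^2=(1-d^3)N(d)\leq(1+d)^3$.

Now we move $q$ to the segment between the primaries, keeping $t$ fixed. For $\omega\in[0,1]$ set
$$
\rho_\omega=(1+t^2+2t\omega)^{-1/2},\qquad r_\omega=t\rho_\omega,\qquad
\psi(\omega)=mg(r_\omega)+\mu g(\rho_\omega)-\frac{m\mu}2.
$$
At $\omega=\cos\gamma$ the two distances are $r$ and $\rho$, and at $\omega=1$ they are
$$
a=\frac t{1+t}<d,\qquad b=\frac1{1+t}>\delta.
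$$
Thus $\psi(\cos\gamma)=\widehat\Omega(q)\geq c_1$ and $\psi(1)=W(a)$. We put $\tau=t/t_1=a\delta/(bd)<1$.

Differentiation gives
$$
\psi'(\omega)=\frac mt(r_\omega-r_\omega^4)+\mu t(\rho_\omega-\rho_\omega^4).
$$
For $\omega\geq\cos\gamma$ we have $a\leq r_\omega\leq r<1/2$, and hence $r_\omega-r_\omega^4\geq a-a^4$. The function $E^{-1/2}-E^{-2}$ is nonnegative and concave for $E\in[1,4]$. So $\rho_\omega-\rho_\omega^4$ is nonnegative and concave in $\omega\in[0,1]$, and therefore at least $\omega(b-b^4)$. For $\cos\gamma\leq\omega\leq1$ we conclude
\begin{align*}
\psi'(\omega)&\geq\omega ab\Big(m(a^{-1}-a^2)+\mu tN(b)\Big)\\
&\geq\omega ab\Big(m(d^{-1}-d^2)+\tau\mu t_1N(\delta)\Big)
=\omega ab\lambda(d+\tau\delta)\geq\omega ab\lambda\tau.
\end{align*}
Integration yields
\begin{equation}\label{eq:integrated}
\frac12ab\lambda\tau\sin^2\gamma\leq W(a)-W(d).
\end{equation}
On the other hand, $W'(d)=0$ implies
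$$
W(a)-W(d)=(d-a)^2\Big(\frac m{ad^2}+\frac\mu{b\delta^2}+\frac12\Big).
$$
Here $d-a=db-a\delta=(1-\tau)db$, so $(d-a)^2=(1-\tau)^2abd\delta/\tau$. Since $b>\delta$ and $a=\tau db/\delta>\tau d$, the bracket is at most $(A+\frac12)/\tau$. Inserting this into \eqref{eq:integrated} and using \eqref{eq:L1} and \eqref{eq:A}, we get
$$
\sin^2\gamma\leq\frac{2A+1}{A-1}\,\frac{(1-\tau)^2}{\tau^3}\leq\frac{3(1-\tau)^2}{\tau^3}.
$$
The right hand side is decreasing in $\tau\in(0,1)$, and $\kappa=k_1^{1/3}\tau\leq\tau$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~A]
On $K_{c_1}$ we have $k<k_1\leq1$. By Proposition~\ref{prop:noflat} and Lemma~\ref{lem:angle}, the set $K_{c_1}$ contains no flat point. Since $K_c\subset K_{c_1}$ for $c>c_1$, Proposition~\ref{prop:criterion} applies.
\end{proof}

\section{The heavy primary}

In this section $1/2<m<1$ and $\nu=2m-1$. All constants, including those hidden in the $O$-notation, are independent of $m$. We begin by eliminating the momentum. For reductions of convexity questions to Hill's region in a similar spirit, see \cite{L1,LS1}.

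\begin{lemma}\label{lem:test}
Let $c>c_1$, $q\in K_c$ and $|w|=1$. There is a $p\in\R^n$ such that $\Sigma_{c,p}$ passes through $q$ with tangent vector $w$ if and only if
\begin{equation}\label{eq:test}
\Omega_w(q)^2\leq2\big(\Omega(q)-c\big)|Jw|^2.
\end{equation}
Hence $\Sigma_c$ fails to be fiberwise convex if and only if \eqref{eq:test} holds for some such pair $(q,w)$ with $V_{ww}(q)\geq0$.
\end{lemma}

\begin{proof}
In terms of $v=p+J(q-q_0)$, the conditions on $p$ read $|v|^2=2(\Omega(q)-c)$ and $\la v,Jw\ra=\Omega_w(q)$. On the sphere defined by the first one, $\la v,Jw\ra$ takes exactly the values of modulus at most $|v||Jw|$. The last assertion now follows from Lemma~\ref{lem:star}.
\end{proof}

\subsection{Loss of convexity near the Lagrange point}
As in Kim's counterexamples for the Euler problem \cite{K}, the obstruction is found by expanding at the saddle point.

\begin{lemma}\label{lem:failure}
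There is a constant $\eta>0$ such that, for every $m\in(1/2,1)$, the hypersurface $\Sigma_c$ fails to be fiberwise convex for some $c\geq c_1+\eta\nu^4\mu^{2/3}$.
\end{lemma}

\begin{proof}
We only use points and vectors in the plane $q_3=0$, where $|Jw|=|w|$. For $|\zeta|\leq1/2$ put
$$
\widetilde V(\zeta)=\delta^{-2}V(L+\delta\zeta),\qquad
\widetilde\Omega(\zeta)=\delta^{-2}\big(\Omega(L+\delta\zeta)-c_1\big).
$$
Then $\widetilde\Omega$ and its gradient vanish at $0$, and $\Hess\widetilde\Omega=\Hess\widetilde V+\mathrm{Id}$. Since $\delta<d$ and $A\leq13$, the derivatives of $\widetilde V$ of any fixed order at least two are bounded independently of $m$.

By \eqref{eq:V2}, $\widetilde V_{ww}(0)=A(3\la w,e\ra^2-1)$ for unit vectors $w$. As a function on the unit circle this has a simple zero at $w_0=(-1,\sqrt2)/\sqrt3$, with derivative of modulus $2\sqrt2A$. The implicit function theorem gives unit vectors $w(s)$ with
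\begin{equation}\label{eq:null}
w(0)=w_0,\qquad\widetilde V_{w(s)w(s)}(sw_0)=0.
\end{equation}
They are defined on an interval $0\leq s\leq s_0\leq1/2$ independent of $m$, and their first two derivatives are uniformly bounded.

By \eqref{eq:V3},
$$
B:=\frac16\widetilde V_{w_0w_0w_0}(0)=\frac2{3\sqrt3}\,\frac\mu{\delta^3}\Big(1-\frac1{k_1t_1}\Big).
$$
Since $k_1>1$ and $t_1^3=k_1m/\mu$, the bracket is at least $1-(\mu/m)^{1/3}\geq\frac13(1-\mu/m)\geq\nu/3$. With \eqref{eq:A} we get $B\geq\nu/8$.

Differentiating \eqref{eq:null} at $s=0$ and using $\la w_0,w'(0)\ra=0$, we find
$$
\Hess\widetilde\Omega(0)\big(w_0,w'(0)\big)=\Hess\widetilde V(0)\big(w_0,w'(0)\big)=-3B.
$$
Consequently
$$
\widetilde\Omega(sw_0)=\frac12s^2+Bs^3+O(s^4),\qquad
\widetilde\Omega_{w(s)}(sw_0)=s+3Bs^2-3Bs^2+O(s^3).
$$
For $q=L+\delta sw_0$ and $w=w(s)$ this means
$$
c:=\Omega(q)-\frac12\Omega_w(q)^2=c_1+\delta^2\big(Bs^3+O(s^4)\big).
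$$
Choose $s$ to be a sufficiently small fixed multiple of $\nu$. By \eqref{eq:A} we then have $c\geq c_1+\eta\nu^4\mu^{2/3}$ with a constant $\eta>0$. Moreover $0<|q|<d$, so $q\in K_c$. Finally $V_{ww}(q)=0$, and \eqref{eq:test} holds with equality.
\end{proof}

\subsection{The threshold}
Set
$$
t_0=\frac23\Big(\frac m\mu\Big)^{1/4},\qquad
r_0=\frac{t_0}{1+t_0}=\frac{2m^{1/4}}{2m^{1/4}+3\mu^{1/4}}.
$$
Since $t_1^3>m/\mu>1$, we have $t_0<t_1$ and $2/5<r_0<d$. If $t\leq t_0$, then $k\leq8/27$ and $kt\leq16/81$. By Lemma~\ref{lem:sigma} and $t\leq r/(1-r)$, every flat point in $K_{c_1}$ therefore satisfies
\begin{equation}\label{eq:far}
t>t_0,\qquad r>r_0.
\end{equation}

\begin{proposition}\label{prop:threshold}
There is a number $c_*$ with
$$
c_1+\eta\nu^4\mu^{2/3}\leq c_*<W(r_0)
$$
such that, for $c>c_1$, the hypersurface $\Sigma_c$ is fiberwise convex if and only if $c>c_*$. For $c_1<c<c_*$ some fiber bounds a nonconvex domain.
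\end{proposition}

\begin{proof}
Let $I$ be the set of $c>c_1$ for which $\Sigma_c$ is not fiberwise convex. It is closed in $(c_1,\infty)$ by Lemma~\ref{lem:star} and compactness of $S^n$. By Lemma~\ref{lem:test}, $c\in I$ implies $(c_1,c]\subset I$. If $c\geq W(r_0)$, then $K_c\subset\{r\leq r_0\}$ by \eqref{eq:axis}, so $c\notin I$ by \eqref{eq:far} and Proposition~\ref{prop:criterion}. Together with Lemma~\ref{lem:failure} this shows that $I=(c_1,c_*]$, with $c_*$ in the stated range.

Pick $(q,w)$ as in Lemma~\ref{lem:test} for the value $c_*$, with $V_{ww}(q)\geq0$. We claim that $Jw\neq0$. Otherwise $w$ is vertical and $\Omega_w(q)=0$, which forces $q_3=0$, and then $V_{ww}(q)<0$ by \eqref{eq:V2}. Hence \eqref{eq:test} is strict for $c_1<c<c_*$. By (H2), adding to $w$ a small multiple of $q$ with the appropriate sign and normalizing makes $V_{ww}(q)$ positive, while \eqref{eq:test} remains true. The corresponding fiber has a negative normal curvature at $q$.
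\end{proof}

\subsection{The size of the gap}
The following estimate completes the proof of Theorem~B.

\begin{proposition}
We have $c_*-c_1=O(\nu^4\mu^{2/3})$.
\end{proposition}

\begin{proof}
On compact subsets of $(1/2,1)$ this follows from $c_*<W(r_0)$. So it suffices to treat $m$ near $1$ and $m$ near $1/2$.

The fibers of $\Sigma_{c_*}$ are limits of strictly convex fibers, and one of them is not strictly convex. By Lemmas~\ref{lem:flat} and~\ref{lem:test} there is a flat point $q\in K_{c_*}$ with a flat direction $w$ satisfying \eqref{eq:test} for $c=c_*$. We fix such a pair for each $m$. Since $\widehat\Omega_w=\Omega_w+q_3w_3$ and $|Jw|^2+w_3^2=1$, the Cauchy--Schwarz inequality gives $\widehat\Omega_w^2\leq2(\Omega-c_*)+q_3^2$. In other words,
\begin{equation}\label{eq:cstar}
c_*\leq\widehat\Omega(q)-\frac12\widehat\Omega_w(q)^2.
\end{equation}

\emph{The case of $m$ near $1$.} By \eqref{eq:far} we have $\delta<\rho<1/t_0\leq1/2$. Hence $1/2\leq1-\rho\leq r<1$ and $g'(r)=O(\rho)$. The equation $V_{ww}=0$ gives $x^2=1/3+O(\mu/\rho^3)$, and \eqref{eq:hat} gives $\widehat\Omega_w=mg'(r)x+O(\mu/\rho^2)$. It follows that
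$$
\widehat\Omega_w^2\geq\frac13g'(r)^2-O(\mu/\rho),\qquad\widehat\Omega\leq g(r)+O(\mu/\rho).
$$
On $(0,1]$ the function $g-(g')^2/6$ has derivative $g'(1-g''/3)\geq0$, so it is at most $3/2$. Thus $c_*\leq3/2+O(\mu/\delta)$. Since $c_1\geq3/2-\mu/2$ by \eqref{eq:hat}, and $\mu/\delta=O(\mu^{2/3})$ by \eqref{eq:A}, we obtain $c_*-c_1=O(\mu^{2/3})$.

\emph{The case of $m$ near $1/2$.} Here $d=1/2+O(\nu)$ by the implicit function theorem. Write
$$
\zeta=q-L=-\xi e+\zeta',\qquad\zeta'\perp e.
$$
Then $\xi>0$ because $|q|<d$. Let $h=\Hess V(L)+\mathrm{Id}$ be the Hessian of $\widehat\Omega$ at $L$. It is the Lorentzian form
$$
h(\zeta,\zeta)=(2A+1)\xi^2-(A-1)|\zeta'|^2.
$$

We claim that $\zeta=O(\nu)$. If not, there is a sequence $m\to1/2$ along which $\nu=o(|\zeta|)$ and $(q,w)$ converges. The limit of $q$ is a flat point for $m=1/2$ with $2/5\leq|q|\leq1/2$ and $\Omega\geq c_1$. By the proof of Theorem~A it has norm $1/2$, so by \eqref{eq:axis} it is the Lagrange point. Hence $\zeta\to0$. From $\widehat\Omega(q)\geq c_1$ and $A\geq4$ we get $|\zeta'|\leq(\sqrt3+o(1))\xi$. In particular $\nu=o(\xi)$, and therefore
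$$
t=1-4\xi+o(\xi),\qquad k=1+o(1),\qquad(kt)^2=1-32\xi+o(\xi),\qquad
\sin\gamma=\frac{|\zeta'|}{r\rho}\leq(4\sqrt3+o(1))\xi.
$$
Now \eqref{eq:sigma} gives $|\sigma|\leq(6\sqrt3+o(1))\xi$, and \eqref{eq:phi} becomes
$$
16-24\sigma=16+24\sigma-512\xi+o(\xi).
$$
So $\sigma=(32/3+o(1))\xi$. Since $32/3>6\sqrt3$, this is a contradiction, and the claim is proved.

For $m=1/2$ the potential is even about $e/2$, so its third derivatives vanish there. By the claim, the third derivatives of $V$, which are also those of $\widehat\Omega$, are thus $O(\nu)$ on the segment from $L$ to $q$. Using $V_{ww}(q)=0$ we get
$$
h(w,w)=1+O(\nu^2),\qquad\widehat\Omega_w(q)=h(\zeta,w)+O(\nu^3),\qquad
2\big(\widehat\Omega(q)-c_1\big)=h(\zeta,\zeta)+O(\nu^4).
$$
As $h(w,w)>0$, the reverse Cauchy--Schwarz inequality $h(\zeta,w)^2\geq h(\zeta,\zeta)h(w,w)$ holds. Hence \eqref{eq:cstar} yields
$$
2(c_*-c_1)\leq h(\zeta,\zeta)\big(1-h(w,w)\big)+O(\nu^4)=O(\nu^4).
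$$
This finishes the proof.
\end{proof}

\section{The problems of Kepler, Hill and Euler}

We now prove Theorem~C. Each of the three Hamiltonians has the form \eqref{eq:H} with $q_0=0$, and in each case $-c_1$ below is its critical value. By Proposition~\ref{prop:criterion} we only need to verify (H1) and (H2) and to exclude flat points from $K_{c_1}$.

\subsection{The rotating Kepler problem}
Here $J$ is as in Section~\ref{sec:r3bp}, $V=1/r$, $d=1$ and $c_1=3/2$. Both hypotheses are immediate. There are no flat points at all, because $3x^2-1$ and $5x^3-3x$ have no common zero.

\subsection{Hill's lunar problem}
With the same $J$ we have
$$
V=\frac1r+q_1^2-\frac12q_2^2-\frac12q_3^2,\qquad
\Omega=\frac1r+\frac32q_1^2-\frac12q_3^2.
$$
So (H1) holds with $d=3^{-1/3}$ and $c_1=3^{4/3}/2$. For a unit vector $w$,
$$
V_{ww}=\frac{3x^2-1}{r^3}+3\la w,e\ra^2-1,\qquad V_{www}=-\frac{3x(5x^2-3)}{r^4}.
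$$
Let $r<d$, so that $r^{-3}>3$. Then $V_{ww}>0$ if $x^2\geq3/5$, and $V_{ww}<0$ if $x=0$. This proves (H2) and excludes flat points.

\subsection{The Euler problem}
Now $J=0$, and $\Omega=V$ is given by \eqref{eq:V} with $m\leq1/2$. The critical point is $de$, where
$$
t_1:=\frac d{1-d}=\sqrt{\frac m\mu}\leq1,\qquad c_1=V(de)=\mu(1+t_1)^2.
$$
Hypothesis (H1) follows from $\rho\geq1-r$. For $r<d$ we have $\tau:=t/t_1<1$ and $k=t_1\tau^3<1$, so (H2) follows from \eqref{eq:V2}.

Let $q\in K_{c_1}$. The inequality $V(q)\geq c_1$ reads
$$
\frac1\rho\geq\frac{t(1+t_1)^2}{t+t_1^2}=1+t-\frac{(t_1-t)^2}{t+t_1^2}.
$$
By \eqref{eq:cosine} we have $2t(1-\cos\gamma)=(1+t)^2-\rho^{-2}\leq2(1+t)(1+t-\rho^{-1})$. Hence
$$
1-\cos\gamma\leq\frac{(1+t)(t_1-t)^2}{t(t+t_1^2)}
=\frac{(1-\tau)^2(1+\tau t_1)}{\tau(\tau+t_1)}\leq\frac{(1-\tau)^2}{\tau^2}\leq\frac{(1-\kappa)^2}{\kappa^2}.
$$
Thus $k\sin^2\gamma\leq2k(1-\cos\gamma)\leq2(1-\kappa)^2$, and $q$ is not flat by Proposition~\ref{prop:noflat}. This proves Theorem~C. \qed

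\end{document}
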